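\documentclass[twoside,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\ho}{\mathrm{hocolim}}
\newcommand{\hq}{/\!\!/}

\begin{document}
\title{On the stable homology of spaces of submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homology of the space of submanifolds of dimension $2k\geq 4$ and codimension $q\geq 3$ in a compact manifold $M$, after stabilisation by unknotted copies of $S^k\times S^k$. The scanning map is shown to be acyclic on the class of saturated submanifolds, with no assumption on the fundamental group. This gives a formula for the stable homology of the isotopy class of every connected submanifold with non-empty boundary. For $q\geq k+2$, the result is the direct analogue of the theorems of McDuff for points and of Cantero and Randal-Williams for surfaces. In lower codimension, the complement of the submanifold enters the answer and the direct analogue is false in general.
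\end{abstract}

\maketitle

\section{Introduction}

Tillmann \cite{Ti} discovered that the stable homology of the mapping class groups is encoded in a cobordism category. Her method is to stabilise a functor on the category until every morphism acts by a homology equivalence, and then to apply the group completion theorem. Together with the computation of \cite{GMTW}, it proves the Madsen--Weiss theorem \cite{MW}. Raptis \cite{Ra} gave a general form of the method and applied it to subcategories of the surface category and to the positive boundary category in dimension $1$. Galatius and Randal-Williams \cite{GRW2}, \cite{GRW3} carried it out in all even dimensions. These results concern abstract manifolds or, equivalently, submanifolds of $\R^\infty$.

Much less is known about the submanifolds of a fixed manifold $M$. Randal-Williams \cite{RW} identified the classifying spaces of the embedded cobordism categories in every dimension and codimension. Their relation with the homology of spaces of submanifolds is given by a theorem of McDuff \cite{McD} for points, and by a theorem of Cantero and Randal-Williams \cite{CRW} for surfaces in simply connected manifolds of dimension at least $5$. (See also \cite{Ka} for surfaces with tangential structures and \cite{Pa} for stabilisation by disjoint union.)

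This paper treats submanifolds of every dimension $2k\geq4$ and every codimension $q\geq3$. Let $M$ be a compact connected manifold of dimension $n=2k+q$, and fix a non-empty boundary condition. Let $\Th(TM)\to M$ be the bundle whose fiber at $m$ is the Thom space of the orthogonal complement of the tautological bundle over $\Gr^+_{2k}(T_mM)$. The scanning map sends an oriented submanifold $W$ to a section $s_W$ of this bundle, and $W$ is the preimage of the zero section $\Gr_{2k}^+(TM)$. We call $W$ \textit{saturated} if the map from $W$ to the homotopy preimage,
\[
W\longrightarrow M\times^h_{\Th(TM)}\Gr^+_{2k}(TM),
\]
is $k$-connected. Let $\E^+_\infty(M)$ be the space of saturated submanifolds, stabilised by connected sum with unknotted copies of $S^k\times S^k$. The simplest case of our main result (Theorem \ref{main}) says that the scanning map
\begin{equation}\label{intro1}
\E^+_\infty(M)\longrightarrow \Gamma_\partial(\Th(TM)\to M)
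\end{equation}
is acyclic. In particular, it is an isomorphism on homology with all local coefficients.

The main theorem allows a tangential structure on the submanifold and another one on its complement. Every connected submanifold $W$ is saturated for a canonical structure of this kind. If $\partial W\neq\emptyset$, we obtain an acyclic map
\begin{equation}\label{intro2}
\ho_g\,\E(W\# g(S^k\times S^k))\longrightarrow \Bun_\partial(TM,\xi)\hq G
\end{equation}
onto a path component of the target (Theorem \ref{every}). Here $\E(W)$ is the space of submanifolds isotopic to $W$, the vector bundle $\xi$ is built from Moore--Postnikov stages of $W$ and of its complement, and $G$ consists of the automorphisms of these stages.

A case of special interest is the space $\E_g$ of unknotted copies of $D^{2k}\# g(S^k\times S^k)$ in $D^n$. Let $B$ be the $k$-connected cover of $\Gr_{2k}(\R^n)$, let $\nu$ be the complement of its tautological bundle, and let $P_k$ denote the $k$-th Postnikov stage. We obtain an acyclic map
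\begin{equation}\label{intro3}
\ho_g\,\E_g\longrightarrow \Omega^n_0\big(D(\nu)\cup_{S(\nu)}P_kS(\nu)\big).
\end{equation}
If $q\geq k+2$, the target is $\Omega^n_0\Th(\nu)$, as the results of \cite{CRW} and \cite{GRW2} would suggest. If $q\leq k$ is even, the scanning map to $\Omega_0^n\Th(\nu)$ is not even a rational homology equivalence (Corollary \ref{false}).

The proof follows the general plan of \cite{Ti}, \cite{GMTW} and \cite{CRW}. The resolutions by discs in section \ref{sec3}, and the use of Moore--Postnikov stages in section \ref{sec5}, are modelled on \cite{GRW3}. The parametrised surgery of section \ref{sec4} is an embedded relative of the surgery on morphisms of \cite{GRW2}. Ambient surgery on a single submanifold goes back to Haefliger \cite{Ha} and Levine \cite{Le}. The new difficulty in low codimension is that the discs which guide the surgeries cannot be moved off the submanifold by general position. We overcome it by working in one homotopy fiber of the scanning map at a time. There the complement of $W$ is always more highly connected over its structure space than $W$ itself, and this produces the discs. A second new ingredient is a comparison of manifolds with one and with two ends, which replaces the computation of the classifying space of the cobordism category.

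All the results are about the limit $g\to\infty$. We do not prove a range of homological stability, and we make no claim for $k=1$ or $q\leq2$.

\medskip
\noindent\textit{Organisation of the paper.} In section \ref{sec2}, we collect some homotopical lemmas and define structures, the scanning map and stabilisation. In section \ref{sec3}, we show that the stable homology of the homotopy fibers of the scanning map is unchanged by gluing on highly connected cobordisms. In section \ref{sec4}, we construct the homology fiber sequences and prove the main theorem. In section \ref{sec5}, we deduce \eqref{intro1}, \eqref{intro2} and \eqref{intro3}.

\section{Preliminaries on Spaces of Submanifolds}\label{sec2}

Throughout the paper, $k\geq2$, $q\geq3$ and $n=2k+q$. Manifolds are smooth and corners are rounded without comment. A \textit{pair} $(N,V)$ is an $n$-manifold with a neat $2k$-dimensional submanifold that is closed as a subset. Its \textit{exterior} is the complement of an open tubular neighbourhood of $V$. Spaces of submanifolds are defined by their families, as in \cite{MW} and \cite{Ku}: a family over a manifold $X$ is a submanifold of $X\times N$, closed as a subset, whose projection to $X$ is a submersion. Boundary conditions are germs along the boundary.

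\subsection{Homotopical lemmas} We use the following facts about composable maps $a,b$ without further mention. Suppose that $ba$ is $r$-connected. If $a$ is $(r-1)$-connected, then $b$ is $r$-connected. If $b$ is $(r+1)$-connected, then $a$ is $r$-connected. A map is \textit{acyclic} if its homotopy fibers have the integral homology of a point.

We need the group completion theorem in the following form, see \cite{McDS} and \cite[\S 6]{ERW}, and compare \cite[\S 2.3]{Ra}.

\begin{theorem}\label{gct}
Let $X_\bullet\to Z_\bullet$ be a map of semi-simplicial spaces such that all face maps induce homology equivalences between the levelwise homotopy fibers. Then each homotopy fiber of $X_0\to Z_0$ maps by a homology equivalence to the corresponding homotopy fiber of $|X_\bullet|\to|Z_\bullet|$.
\end{theorem}

The next lemma is a form of a standard selection theorem (cf. \cite{Us}). Let $\K$ be a simplicial complex and let $\K_p\subseteq\K$ be a subcomplex for each $p\in D^m$. A \textit{selection} is a map $s$ from a subset of $D^m$ to $|\K|$ with $s(p)\in|\K_p|$.

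\begin{lemma}\label{select}
Suppose that every $\K_p$ is contractible and that $\{p:\sigma\in\K_p\}$ is open for every simplex $\sigma$. Then there is a selection on $D^m$, and every selection on $\partial D^m$ is homotopic through selections to one that extends to $D^m$.
\end{lemma}
\begin{proof}
If a selection $s$ is given on $\partial D^m$, replace its barycentric coordinates $\lambda$ by $\max(\lambda-\epsilon,0)$ for a small $\epsilon$ and normalise. Then each $p\in\partial D^m$ has a neighbourhood in $\partial D^m$ that is mapped into $|\K_p|$.

We construct finite open covers $\mathcal U_0,\dots,\mathcal U_m$ of $D^m$ and non-empty finite complexes $L_U$ for their members. We require that $L_U\subseteq\K_p$ for $p\in\overline U$ and that $s(U\cap\partial D^m)\subseteq|L_U|$. For $U\in\mathcal U_r$ with $r>0$, we also require that the union of the $L_V$, over the $V\in\mathcal U_{r-1}$ that meet $U$, is contained and null-homotopic in $L_U$. Given $\mathcal U_{r-1}$ and $p$, the union of the $L_V$ with $p\in\overline V$ lies in $\K_p$, so it is null-homotopic in a finite subcomplex of $\K_p$. This subcomplex serves for a small neighbourhood of $p$, and compactness gives $\mathcal U_r$.

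Now triangulate $D^m$ so finely that every $r$-simplex lies in some $U\in\mathcal U_r$. Extend $s$ over the skeleta, mapping such a simplex into $|L_U|$.
\end{proof}

\begin{lemma}\label{exterior}
Let $D(\nu)\cup_{S(\nu)}E\to D(\nu')\cup_{S(\nu')}E'$ be a weak homotopy equivalence, given by a map $E\to E'$ and a map of vector bundles $\nu\to\nu'$ of rank $q$ over an $r$-connected map $V\to V'$, where $r\geq-1$. Then $E\to E'$ is $(r+q-1)$-connected.
\end{lemma}
\begin{proof}
Since $q\geq3$, the inclusions of $E$ and $E'$ in the two unions are $2$-connected. So $E\to E'$ is an equivalence of fundamental groupoids. For any local coefficients, the long exact sequences and the Thom isomorphism give $H_i(E',E)\cong H_{i+1-q}(V',V)$, with the coefficients on the right twisted by the orientation character. This vanishes for $i\leq r+q-1$, and the Hurewicz theorem applies.
\end{proof}

\subsection{Structures on pairs}

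\begin{definition}
A \textit{structure} $\theta$ consists of a space $B$ with vector bundles $\gamma$ and $\nu$ of ranks $2k$ and $q$, a map from the sphere bundle $S=S(\nu)$ to a space $C$, and a vector bundle $\xi$ over
\[
Y=D(\nu)\cup_S C
\]
with $\xi|_B=\gamma\oplus\nu$. A \textit{$\theta$-structure} on a pair $(N,V)$ is a bundle map $f:TN\to\xi$ such that
\begin{itemize}
\item[(i)] $f^{-1}(B)=V$ and $f(TV)\subseteq\gamma$,
\item[(ii)] the map $N\setminus V\to Y\setminus B$ extends continuously to the spherical blow-ups along $V$ and $B$, by the map $S(TN/TV)\to S$ that $f$ induces on normal bundles.
\end{itemize}
Families of $\theta$-structures are required to be continuous on the blow-ups.
\end{definition}

Up to a contractible choice, a $\theta$-structure is a map $V\to B$ covered by maps of the tangent and normal bundles, together with an extension of the induced bundle map on the normal sphere bundle to a bundle map $TE\to\xi|_C$ on the exterior $E$. We use this description for obstruction theory. A homotopy of $\theta$-structures given near a closed subset can be extended by cutting off the time parameter.

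Suppose that $(N,V)$ and $(K,W)$ have $\theta$-structures. A \textit{$\theta$-immersion} is an immersion $\phi:N\to K$ with $\phi^{-1}(W)=V$, together with a homotopy from the pulled back structure to the given one. We define $\theta$-embeddings similarly.

\begin{lemma}\label{lift}
Suppose that $K\to Y$ is a weak homotopy equivalence and $W\to B$ is $d$-connected, where $0\leq d\leq k$. Then a $\theta$-immersion into $(K,W)$ extends, for any given extension of the structure on its source, over
\begin{itemize}
\item[(a)] a handle pair $(D^i\times D^{n-i},D^i\times D^{2k-i})$ with $i\leq d$,
\item[(b)] a handle of index at most $d+1$ attached away from the submanifold.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The map $D^i\to B$ lifts to $W$ up to homotopy relative to the boundary, and the lift is covered by maps of the tangent and normal bundles. Since $i<2k$, the Smale--Hirsch theorem makes the tangential map homotopic to the derivative of an immersion $D^i\times D^{2k-i}\to W$. The normal map extends this immersion to a tubular neighbourhood.

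(b) By Lemma \ref{exterior}, the map from the exterior of $W$ to $C$ is $(d+1)$-connected. Lift the core of the handle to the exterior and apply the Smale--Hirsch theorem there.
\end{proof}

Note that $2(k+1)<n$. Hence the cores of the handles in (b) can be made embedded and disjoint by a small perturbation.

\subsection{The scanning map} Let $\Psi_\theta(N,\delta)$ be the space of submanifolds $W$ of $N$ with a $\theta$-structure $f$ on $(N,W)$, subject to a boundary condition $\delta$. Let $\Bun(N,\delta)$ be the space of bundle maps $TN\to\xi$ with the underlying boundary condition. The \textit{scanning map} is the forgetful map
\[
\Psi_\theta(N,\delta)\to\Bun(N,\delta),\qquad (W,f)\mapsto f.
\]

\begin{proposition}\label{hprinciple}
If $N$ is connected and non-compact, then the scanning map is a weak homotopy equivalence.
\end{proposition}
\begin{proof}
We adapt the arguments of \cite{RW} and \cite[Theorem 3.22]{GRW1}. Gromov's theorem (\cite{Gr}, see \cite[Theorem 1.1]{Ku}) identifies the values of a microflexible $\mathrm{Diff}$-invariant sheaf $\Psi$ on such a manifold, with any boundary condition, with a space of sections of a bundle with fiber $\Psi(\R^n)$, naturally in $\Psi$. The sheaf $\Bun$ is flexible. So it suffices to show that $\Psi_\theta$ is microflexible and to treat $N=\R^n$.

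For a short time, a deformation of a compact family of submanifolds near a compact set is induced by a family of compactly supported ambient isotopies. These extend the deformation of the submanifolds. After pulling back along them, it remains to extend a homotopy of structures on a fixed family of pairs, which is always possible. Hence $\Psi_\theta$ is microflexible.

Evaluation at $0$ identifies $\Bun(\R^n)$ with the frame bundle of $\xi$. Let $U_1\subseteq\Psi_\theta(\R^n)$ be defined by $0\notin W$. Let $U_0$ consist of those $(W,f)$ for which the squared distance from $0$ has a unique minimum on $W$, this minimum is non-degenerate, and the segment joining it to $0$ maps into the open disc bundle $\mathring D(\nu)$. These open sets cover $\Psi_\theta(\R^n)$. Expand from $0$ in the case of $U_1$, and from the nearest point in the other cases. This shows that $U_1$, $U_0$ and $U_0\cap U_1$ map by weak homotopy equivalences to the frame bundles over $Y\setminus B$, $\mathring D(\nu)$ and $\mathring D(\nu)\setminus B$ respectively. The result follows by taking homotopy pushouts.
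\end{proof}

\begin{definition}
Let $M$ be compact. For $f\in\Bun(M,\delta)$, let $B_f$ be the homotopy pullback of $M\to Y\leftarrow B$. Say that $(W,f)\in\Psi_\theta(M,\delta)$ is \textit{saturated} if the canonical map $W\to B_f$ is $k$-connected. Let $\E^\theta(M,\delta)$ be the space of saturated elements.
\end{definition}

\subsection{Boxes and stabilisations}\label{models} For $0\leq d\leq k$, consider the pair $\HH^d$ formed by
\[
\{(x,y,z)\in\R^{d+1}\times\R^{2k-d}\times\R^{q-1}:|x|\leq2,\ |y|\leq1,\ |z|\leq1\}
\]
and its submanifold $\{|x|=1,z=0\}$. It is a neighbourhood of a $d$-sphere in the submanifold together with a spanning disc in the complement. Let $\omega:\R^{d+1}\to S^{d+1}$ be the inverse stereographic projection, which takes the unit sphere to the equator. Then
\[
\iota(x,y,z)=((2-y_1)\omega(x),y_2,\dots,y_{2k-d},z)
\]
embeds $\HH^d$ in a linear pair $(\R^n,\R^{2k})$. A $\theta$-structure on $\HH^d$ is \textit{trivial} if it extends along $\iota$. A trivial structure is determined up to homotopy by its germ at a point of the sphere, and this germ is arbitrary.

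A \textit{$d$-box} is a copy of the half $\{x_0\geq0\}$ of $\HH^d$. Its \textit{flat face} is $\{x_0=0\}$. Its \textit{core} over $y$ is the half-disc $H_y=\{|x|\leq1,x_0\geq0\}\times\{(y,0)\}$, which meets the submanifold in a $d$-disc $D_y$. A box is obtained from its flat face by attaching a handle pair of index $d$ and then a handle of index $d+1$. It is also a standard disc pair, so every structure on it extends to a trivial structure on $\HH^d$.

Embed $S^k\times S^k$ in $\R^{2k+1}\subset\R^n$ as the boundary of a tubular neighbourhood of the standard $k$-sphere, and form the pair
\[
\Sigma=(D^n,\ D^{2k}\#(S^k\times S^k)).
\]
The two factor spheres $e_1,e_2$ meet once and bound discs on opposite sides in $\R^{2k+1}$. Thus $\Sigma$ is a plumbing of two copies of $\HH^k$. Divide $\partial\Sigma$ into two standard disc pairs $\partial_-\Sigma$ and $\partial_+\Sigma$. Starting from either of these, $\Sigma$ consists of a collar and two $k$-boxes. The first box has a standardly placed flat face and its disc closes up to $e_1$. The second is attached along a meridian of the first and its disc closes up to $e_2$.

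\begin{definition}
A \textit{stabilisation} of $(M,\delta)$ is obtained by attaching $\Sigma$ along $\partial_-\Sigma$ to a standard disc pair in the boundary, and extending $\delta$ to a $\theta$-structure on $\Sigma$ that is trivial on both copies of $\HH^k$.
\end{definition}

Stabilisations exist at every point of the boundary submanifold. They attach $k$-cells to $W$ and leave the homotopy type of $M$ unchanged, so they preserve saturation. Fix a sequence of stabilisations $(M,\delta)\subset(M_1,\delta_1)\subset\cdots$, each attached along $\partial_+\Sigma$ of the previous one. We obtain the \textit{stable scanning map}
\begin{equation}\label{scan}
\ho_g\,\E^\theta(M_g,\delta_g)\longrightarrow\ho_g\,\Bun(M_g,\delta_g)\simeq\Bun(M,\delta).
\end{equation}

\section{The Spaces $\A(K,\delta)$}\label{sec3}

\subsection{Definition of $\A(K,\delta)$} From now on until Theorem \ref{main}, we assume that $B$ is connected. Let $K$ be an $n$-manifold with a bundle map $f_K:TK\to\xi$. Say that $K$ is \textit{full} if $K\to Y$ is a weak homotopy equivalence. A \textit{marked submanifold} of $K$ is a submanifold $W$ with a $\theta$-structure $f$ on $(K,W)$ and a path of bundle maps from $f$ to $f_K$. For compact $K$ and a marked boundary condition $\delta$, let $\A(K,\delta)$ be the space of marked submanifolds for which $W\to B$ is $k$-connected.

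Markings are transported by ambient isotopies. If $K$ is enlarged without changing its homotopy type, then $f_K$ and the path extend uniquely up to contractible choice. We fix a sequence of stabilisations at a disc in $\partial K$, called the \textit{base disc}, and write
\[
\A_\infty(K,\delta)=\ho_g\,\A(K_g,\delta_g).
\]

Let $K'\subset K$ agree near the base disc. A fixed marked submanifold in the closure of $K\setminus K'$, which is $(k-1)$-connected relative to its intersection with $K'$, induces a \textit{gluing map} $\A_\infty(K',\delta')\to\A_\infty(K,\delta)$. We say that the gluing is a \textit{stable equivalence} if this map is an integral homology equivalence. Gluing a collar pair, with any marking, is a weak homotopy equivalence. Hence gluing maps that belong to a connected family agree up to weak homotopy equivalences of their sources and targets.

\subsection{Stabilisations at other places}

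\begin{proposition}\label{stabs}
Every stabilisation away from the base disc is a stable equivalence.
\end{proposition}
\begin{proof}
The stabilisations with a given source, placed at a given component of the boundary submanifold, form a connected family. Indeed, the attaching disc can be moved along the component, $\Sigma$ admits reflections in a tangential and in a normal direction, and trivial structures with a given germ are homotopic. The same holds for the stabilisations with a given target.

Let $\sigma'$ be a stabilisation, and first suppose that it is placed at the same component as the base disc. It gives maps $\sigma':\A_g\to\A_g'$ that commute with the maps $\sigma$ of the fixed sequence. By the previous paragraph, $\sigma'$ and $\sigma$ have the same kernel in $H_*(\A_g)$ and the same image in $H_*(\A'_{g+1})$. So $\sigma'$ is an isomorphism in the colimit.

In general, choose small discs in the two components, away from the stabilisations, and identify them. For a non-empty finite subset $I$ of this disc, let $\widetilde\A_I$ be the space of $W\in\A(K,\delta)$ with disjoint arcs in $W$ joining the two copies of each point of $I$. Since $W$ is connected and has dimension at least $4$, there is an arc disjoint from any finite set of arcs. Over a family of submanifolds, consider the complex whose vertices are locally defined families of arcs and whose simplices at a parameter $p$ are the sets that are disjoint at $p$. Lemma \ref{select} applies to it and shows that $\ho_I\widetilde\A_I\to\A(K,\delta)$ is a weak homotopy equivalence. This is natural under both stabilisations.

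By isotopy extension, $\widetilde\A_I$ fibers over the space of systems of arcs in $K$ with a germ of a marked submanifold along them. The stabilisations induce equivalences of these base spaces. Removing arcs from $W$ does not affect the $k$-connectivity of $W\to B$, so the fibers have the form $\A(K',\delta')$, where $K'$ is the exterior of the arcs. The two components are joined in $\delta'$. Hence the first case applies to the fibers, and the result follows.
\end{proof}

\subsection{Handle attachments} Let $K$ be full. Let $H\subset K$ be a $d$-box, $0\leq d\leq k$, that meets $\partial K$ in its flat face and has a fixed marking that extends $\delta$. The gluing map from the closure of $K\setminus H$ to $K$ is called a \textit{handle attachment}. It attaches a handle of index $2k-d\geq k$ to $W$.

For a non-empty finite set $I\subset\mathrm{int}\,D^{2k-d}$, consider the marked submanifolds that agree with the fixed one near the cores $H_y$, $y\in I$, and for which $W\setminus\bigcup_{y\in I}D_y\to B$ is $k$-connected. Let $\A_I$ be the stabilised space of these. It is equivalent to the space $\A_\infty$ of the complement of thin boxes around the cores. Thus each map $\A_{I\cup\{y\}}\to\A_I$ is a handle attachment, and each map $\A_{\{y\}}\to\A_\infty(K,\delta)$ is the given handle attachment up to an equivalence of its source.

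\begin{proposition}\label{resolution}
The map $\ho_I\A_I\to\A_\infty(K,\delta)$ is a weak homotopy equivalence.
\end{proposition}
\begin{proof}
A \textit{cut} of $W$ over $y$ is a $\theta$-embedding of a neighbourhood of $H_y$ into $(K_g,W)$, for some $g$, which is the inclusion with the constant homotopy near the flat face. Call a finite set of cuts a \textit{system} if the images of their cores are disjoint and the complement in $W$ of their $d$-discs is $k$-connected over $B$. Let $\widetilde\A_I$ be the stabilised space of submanifolds with a system of cuts over $I$.

The inclusion $\A_I\to\widetilde\A_I$ is a weak homotopy equivalence. Indeed, $\widetilde\A_I$ fibers over the space of the underlying embeddings into $K_g$. This space is contractible, by shrinking each half-disc towards its flat face. In the fiber over the inclusion, the given homotopies make the structure standard near the cores, and the path of the marking there is unique up to contractible choice.

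Given a family over $D^m$, form the complex whose vertices are locally defined families of cuts, and whose simplices at $p$ are the systems. By isotopy extension, every cut extends to a local family and being a system is an open condition. By Lemma \ref{select}, it suffices to show that the complex at each $p$ is contractible.

Suppose that $d<k$. Lemma \ref{lift} gives a $\theta$-immersion of the box, relative to its flat face. By general position, the core over a new value of $y$ can be made embedded and disjoint from finitely many given cores. Removing discs of dimension $d<k$ preserves $k$-connectivity. So every finite subcomplex lies in a cone.

Suppose that $d=k$. We make two observations.

(i) \textit{A $\theta$-immersion of a neighbourhood of $D_y$ can be changed by connected sum with a parallel copy of $e_1$ or $e_2$ in a stabilisation.} The sum is formed in an immersed boundary connected sum $(D^k\times D^k)\natural(S^k\times D^k)$. By triviality, the structure near this manifold extends over $(D^k\times D^k)\natural D^{2k}$, in which the sphere is unknotted. There the new disc is isotopic to the old one, and the isotopy provides its thickening and its homotopy of structures.

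(ii) \textit{Removing a $k$-disc that has a dual sphere null-homotopic in $B$ preserves $k$-connectivity over $B$.} Here a dual sphere is an embedded $k$-sphere meeting the disc transversely in one point. Indeed, the manifold is the wedge of the complement of the disc with the dual sphere, up to homotopy.

Now let $v_1,\dots,v_r$ be the vertices of a finite subcomplex, with discs $D_1,\dots,D_r$. Take parallel copies $D_i'$ over new and distinct values of $y$. Choose $D_i'$ so close to $D_i$ that it misses $D_i$ and every $D_j$ disjoint from $D_i$, and make it transverse to all the other discs. Choose $r$ stabilisations beyond all the cuts. Replace $D'_i$ by its connected sum with the sphere $e_1$ of the $i$-th stabilisation, along an arc that avoids all discs. This is possible because $k\geq2$. Now $D_i'$ has arbitrarily many disjoint dual spheres, the parallel copies of $e_2$, and they miss all the other discs.

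We remove each point of $D_i'\cap D_j'$ by Norman's trick \cite{No}. That is, we tube $D_i'$ into an unused dual sphere of $D_j'$, along an arc in $D_j'$. Choose these arcs to be disjoint and to avoid the finitely many other points where $D_j'$ meets an old or a new disc. Then no new intersections arise. We obtain disjoint discs $D_i''$, each with a further dual sphere that misses all the other discs. By (i), their neighbourhoods are $\theta$-embedded. By Lemma \ref{lift}(b), they extend to cuts $v_i''$. By general position, we may assume that the new cores meet each other and the old cores nowhere outside $W$.

By (ii), all the $v_i''$ together form a system. For the same reason, if $\{v_i\}_{i\in J}$ is a system, then so is $\{v_i,v_i''\}_{i\in J}$. Hence the finite subcomplex can be deformed into a simplex. Finally, the complex is non-empty: start with the immersed disc given by Lemma \ref{lift}(a) and remove its double points in the same way.
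\end{proof}

\begin{lemma}\label{cancel}
Let $I$ be non-empty and $y\notin I$. The map $\A_{I\cup\{y\}}\to\A_I$ can be precomposed with a handle attachment so that the composite is a stable equivalence.
\end{lemma}
\begin{proof}
Join $y$ to some $y'\in I$ by an arc that avoids the rest of $I$. The part of $H$ over a neighbourhood of this arc, with the thin box over $y'$ removed, is a collar of a standard disc pair in the boundary. It is the union of the thin box over $y$ and a neighbourhood of the product of the core with the remaining arc. If $d<k$, the latter is a $(d+1)$-box. Its attachment followed by the given map is the gluing of a collar.

If $d=k$, the same description shows that the box over $y$ is standardly placed in a collar that carries a fixed marking. So it is the first box of a copy of $\Sigma$, starting from $\partial_+\Sigma$, and the structure at $e_1$ is trivial. Place the second box of $\Sigma$ along its meridian. One half of the copy of $\HH^k$ at $e_2$ lies in the first box. Extend the structure on this half to a trivial structure, and use this to mark the second box. The composite of the two handle attachments is a stabilisation, so Proposition \ref{stabs} applies.
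\end{proof}

\begin{theorem}\label{handles}
Every handle attachment is a stable equivalence.
\end{theorem}
\begin{proof}
Assume inductively that all handle attachments induce isomorphisms in degrees less than $m$. The poset of non-empty finite sets $I$ is contractible. So, in the spectral sequence of $\ho_I\A_I$, each row below $m$ is concentrated in column $0$ from the second page on. By Proposition \ref{resolution}, the group $H_m(\A_\infty(K,\delta))$ is generated by the images of the groups $H_m(\A_{\{y\}})$. These images are all equal. Hence all handle attachments are surjective in degree $m$.

In Lemma \ref{cancel}, the first map is now surjective in degree $m$ and the composite is bijective. Therefore $\A_{I\cup\{y\}}\to\A_I$ is bijective in degree $m$. So row $m$ is also concentrated in column $0$, and $\A_{\{y\}}\to\A_\infty(K,\delta)$ is bijective in degree $m$.
\end{proof}

\subsection{Highly connected cobordisms}

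\begin{theorem}\label{cobordisms}
Let $K$ be full, and let $Q\subset\partial K$ be a finite disjoint union of $(n-1)$-discs away from the base disc. Suppose that the boundary submanifold meets $Q$ in a closed manifold $P\subset\mathrm{int}\,Q$. Let $V\subset[0,1]\times\mathrm{int}\,Q$ be a marked cobordism from $P$ to $P'$ such that $(V,P)$ is $(k-1)$-connected. Then gluing $V$ is a stable equivalence.
\end{theorem}
\begin{proof}
We first arrange that the abstract manifold $V$ is built from $P$ with handles of index at least $k$. Wall \cite{Wa2} shows that an $r$-connected cobordism of dimension at least $r+4$ has a decomposition without handles of index at most $r$. This covers $k\geq3$.

If $k=2$, cancel the $0$-handles. For each $1$-handle, choose a circle that runs once over it, runs over no other $1$-handle, and is null-homotopic in $V$. Surgery on these circles replaces the $1$-handles by $2$-handles. With suitable framings, it replaces $V$ by a connected sum with copies of $S^2\times S^2$. This sum is realised by precomposing $V$ with stabilisations, which is harmless by Proposition \ref{stabs}.

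Thus $V$ is built from $P'$ with handles of index at most $k$, in increasing order. We realise them by boxes (cf. \cite{Ro}). Let $d$ be the lowest index, and let $D$ be the core of a $d$-handle, so that $\partial D\subset P'$. Since $(V,P')$ is $(d-1)$-connected, Lemma \ref{exterior} shows that the exterior of $V$ is $d$-connected relative to the exterior of $P'$. So a push-off of $D$ is the round face of a half-disc in the exterior of $V$ whose flat face lies in $\{1\}\times Q$. This half-disc is embedded by general position, and it thickens to a $d$-box.

Remove this box and repeat. In the end, the cobordism is abstractly a product. Its exterior is then a union of simply connected $h$-cobordisms of dimension $n\geq7$, which are products on the sides. By the $h$-cobordism theorem, the remaining pair is a collar. Hence the gluing map is a composite of a collar and handle attachments, and Theorem \ref{handles} applies.
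\end{proof}

\section{The Cobordism Categories $\mathcal{C}(Q)$}\label{sec4}

\subsection{Definition of $\mathcal{C}(Q)$} Let $M$ be compact and full, with a base disc. Suppose that $B$ has the homotopy type of a complex with finite $k$-skeleton. Let $Q\subset\partial M$ be a non-empty finite disjoint union of discs, away from the base disc and the boundary submanifold. Let
\[
N=M\cup([0,\infty)\times Q),
\]
and extend $f_M$ and the boundary condition constantly along the ends. Let $t:N\to[0,\infty)$ be the projection, with $t=0$ on $M$. We write $W_{\leq s}$, $W_{[s,s']}$ and $W_s$ for the parts of $W$ where $t$ has the indicated values. The space $\Psi(Q)$ of all marked submanifolds of $N$ is a homotopy fiber of the scanning map, so it is weakly contractible by Proposition \ref{hprinciple}.

\begin{definition}
Let $0\leq j\leq k$. A set of positive regular values of $t|_W$ is \textit{$j$-admissible} if, for all $s<s'$ in the set, the pair $(W_{[s,s']},W_s)$ is $(j-1)$-connected, and, for all $s$ in the set, the map $W_{\leq s}\to B$ is $j$-connected.
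\end{definition}

Let $X^j_\bullet(Q)$ be the semi-simplicial space whose $r$-simplices are the $W\in\Psi(Q)$ with a $j$-admissible set $s_0<\dots<s_r$. The values $s_i$ are given the discrete topology. Let $Z_\bullet(Q)$ have as $r$-simplices the sets $s_0<\dots<s_r$ with a marked submanifold of $[s_0,\infty)\times Q$ for which the $s_i$ are regular and the pairs $(W_{[s_i,s_{i+1}]},W_{s_i})$ are $(k-1)$-connected.

Thus $Z_\bullet(Q)$ is the usual poset model (cf. \cite{GRW1}, \cite{RW}) for the nerve of the category $\mathcal C(Q)$ of marked cobordisms that are $(k-1)$-connected relative to their incoming boundary. We only use this model. Restriction defines a map $X_\bullet^k(Q)\to Z_\bullet(Q)$. Our next aim is to show that $|X^k_\bullet(Q)|$ is weakly contractible.

\subsection{The surgery move} Fix $0\leq j<k$. Let $W\in\Psi(Q)$, let $T>1$, and let $\J$ be a finite set of disjoint closed intervals of regular values in $(0,T-1)$. We use the coordinates $(x,y,z)$ of $\HH^j$.

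\begin{definition}
A \textit{surgery datum} for $(W,\J)$ is given by a number $c\in(0,T-1)$ outside the intervals and an embedding $e$ into $\mathrm{int}\,N$ of a neighbourhood of the union of the disc $\{|x|\leq1,\ y=0,\ z=0\}$ and the segment
\[
\{x=0,\ y=0,\ z=(z_1,0,\dots,0),\ 0\leq z_1\leq T+1-c\},
\]
such that
\begin{itemize}
\item[(a)] $e^{-1}(W)=\{|x|=1,z=0\}$,
\item[(b)] $te=c+z_1$ near the segment,
\item[(c)] near the disc, the preimage under $te$ of each interval above $c$ is empty, and that of each interval below $c$ is a slab $a\leq x_0\leq a'$, with $-1<a<a'<-\frac12$, on which $te$ is an increasing affine function of $x_0$.
\end{itemize}
The datum also includes an extension along $\iota$ of the $\theta$-structure induced near the disc. The image of the disc and the segment is called its \textit{core}.
\end{definition}

We define a deformation of $W$ in $\{t\leq T\}$, supported in an arbitrarily small neighbourhood of the core. Rescale $y$ so that $\{|x|\leq1,|y|\leq1,z=0\}$ lies in this neighbourhood. Let $\eta>0$ be small, let $v$ be the first unit vector of the $y$-space, and let $\rho$ be the distance of $(x,y)$ from $(0,-\eta v)$. Choose a smooth function $\beta$ that equals $1$ for $\rho\leq5\eta/4$, equals $0$ for $\rho\geq7\eta/4$, and has negative derivative in between. We replace the cylinder $\{|x|=1,|y|\leq1,z=0\}$ by
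\[
h=\{|x|^2=\varphi(|y|),\ |y|\leq1,\ z=(b\beta(\rho),0,\dots,0)\}.
\]
Here $\varphi\leq1$ is a smooth even function that equals $1$ near $1$, with $\varphi'(r)>0$ whenever $r>0$ and $\varphi(r)<1$. The number $b$ and the function $\varphi$ vary in three stages.
\begin{itemize}
\item[(1)] With $b=0$, move $\varphi$ linearly from the constant $1$ to a function with $\varphi(r)=\eta^2/4+r^2$ for $r\leq\frac12$.
\item[(2)] Increase $b$ from $0$ to $T+1-c$.
\item[(3)] Deform $\varphi$ so that $\varphi(r)=\mu+r^2$ for $r\leq\frac12$, where $\mu$ decreases from $\eta^2/4$ to $-\eta^2$.
\end{itemize}
The only singularity occurs at $\mu=0$ and $x=y=0$. It lies at the level $T+1$, so the family is smooth in $\{t\leq T\}$.

We determine the critical points of $t|_h$ that pass through the intervals. In stage (1), there is the single point $x=(-\sqrt{\varphi(0)},0,\dots,0)$, $y=0$. It has index $2k-j$ and it moves upwards through the intervals below $c$. In stages (2) and (3), near the origin, we have
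\[
\rho^2=\mu+|y|^2+|y+\eta v|^2
\]
on $h$. The critical points of this function form a sphere of minima at $y=-\eta v/2$, as long as this sphere exists, and the two points $x=0$, $y=\pm\sqrt{-\mu}\,v$ when $\mu<0$. All of them have $\rho\leq\eta$, except for the point $(0,\sqrt{-\mu}\,v)$.

Hence, in stage (2), a horizontal cap $S^j\times D^{2k-j}$ moves upwards through the intervals above $c$. Relative to its boundary, it consists of handles of index $2k-j$ and $2k$. In stage (3), the point $(0,\sqrt{-\mu}\,v)$ moves downwards through these intervals. At this point, $\rho$ has a minimum in the $x$-directions and a maximum in the others, so $t$ has index $j+1$. At any time, at most one value in the intervals is critical.

At the end of the move, $h$ contains the $(j+1)$-disc $A=h\cap\{y\in\R_+v\}$, on which $\beta=0$. Its boundary is the parallel sphere $\{|x|=1,y=v\}$.

\begin{lemma}\label{marking}
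The marking of $W$ extends over the move in $\{t\leq T\}$, continuously in the datum. At the end, the map $A\to B$ is homotopic to the map of the flat disc spanned by $\iota(S^j)$ that the datum provides.
\end{lemma}
\begin{proof}
Stages (1) and (2) are ambient isotopies, so they transport the marking. Stage (3) is an isotopy of the pair $\{t\leq T\}$ until the critical point is just above $T$, say in $(T,T+\frac12)$. From then on, it is an isotopy of the part of the model in $\{t\leq T+\frac12\}$. It therefore suffices to extend the marking from $T$ to $T+\frac12$ at that one moment.

Up to collars, this extension is over a neighbourhood of the half-disc
\[
\{|x|^2\leq\varphi(|y|),\ y\in[0,1]v\}.
\]
Its round face is $A$, and it is attached along the parallel disc $\{|x|\leq1,y=v\}$, thickened by the remaining coordinates. Attaching the same half-disc along the same parallel disc to $\HH^j$ gives the linear pair, since it fills in the inner hemisphere in the formula for $\iota$. So the extension is exactly the one included in the datum. The path of the marking extends because the ambient homotopy type does not change.
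\end{proof}

\begin{lemma}\label{preserve}
Consider finitely many surgery data with disjoint cores, and perform each move up to an arbitrary time. Let $W'$ be the result, and let $W^\circ$ be the complement in $W$ of the open cylinders. Let $s<s'$ be values in the intervals that are regular for $W'$. Then the inclusions
\[
W^\circ_{[s,s']}\cup W'_s\subseteq W'_{[s,s']}\qquad\text{and}\qquad W^\circ_{\leq s'}\subseteq W'_{\leq s'}
\]
are $j$-connected. Consequently, a set of such values that is $(j+1)$-admissible for $W$ is also $(j+1)$-admissible for $W'$.
\end{lemma}
\begin{proof}
It suffices to show that $h_{[s,s']}$ is $j$-connected relative to the union of $h_s$ and its side $|y|=1$, and that $h_{\leq s'}$ is $j$-connected relative to its side. If $s>c$, this holds because all handles have index at least $j+1$.

In the other cases, we follow the pair in time. At the start, it is a product with $(D^{2k-j},\partial D^{2k-j})$. It changes only when a critical point crosses one of the levels. In stages (1) and (2), handles of index at least $2k-j\geq j+2$ enter at $s$ or leave at $s'$. In stage (3), a handle of index $j+1$ enters at $s'$. Each of these changes preserves $j$-connectivity.

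The spheres of the data have codimension $2k-j\geq j+2$ in $W$ and are transverse to the levels. So the inclusion of $W^\circ$ in $W$ is $(j+1)$-connected on each of the parts $W_{\leq s}$, $W_{[s,s']}$ and $W_s$. Therefore $W^\circ$ satisfies the admissibility conditions if $W$ does. Attaching cells of dimension at least $j+1$ preserves them.
\end{proof}

\begin{lemma}\label{complete}
Suppose that $\J$ is non-empty and that the values in its intervals form a $j$-admissible set. Then there are finitely many surgery data with disjoint cores whose completed moves make this set $(j+1)$-admissible. Their cores can be chosen disjoint from those of finitely many given data.
\end{lemma}
\begin{proof}
Treat each interval as a single level, extending all constructions across it as products. Call these levels $s_0<\dots<s_r$.

Since $B$ has finite $k$-skeleton, there are finitely many maps $(D^{j+1},S^j)\to(B,W_{\leq s_0})$ whose attachment makes $W_{\leq s_0}\to B$ into a $(j+1)$-connected map \cite{Wa1}. For each of them, trivialise $\gamma$ and $\nu$ over the disc. This defines a $\theta$-structure on the linear pair around $D^{j+1}\subset\R^{2k}$, whose restriction to $S^j$ factors through bundle maps to $W$. By the Smale--Hirsch theorem, a neighbourhood of $S^j$ has a corresponding $\theta$-immersion into $\{t<s_0\}$. By Lemma \ref{lift}(b), it extends over the image of $\iota$.

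Next consider $V=W_{[s_i,s_{i+1}]}$ and $P=W_{s_i}$. Since $(V,P)$ is a $(j-1)$-connected finite pair, there are finitely many discs $(D^j,\partial D^j)\to(V,P)$ whose attachment makes $P\to V$ into a $j$-connected map. By Lemma \ref{exterior}, the exterior of $V$ is $j$-connected relative to the exterior of $P$. So a push-off of each such disc is the round face of a half-disc in the exterior with flat face at the level $s_i$.

If $i>0$, we continue this half-disc down to $s_{i-1}$. The boundary of its flat face extends to a cylinder in $W_{[s_{i-1},s_i]}$ that ends at $s_{i-1}$, by $(j-1)$-connectivity. The flat face then extends to a cylinder in the exterior, by Lemma \ref{exterior} again. Repeating this, we obtain a half-disc with flat face at $s_0$. Embed it by general position and thicken it to a $j$-box. Extend the structure on the box to a trivial structure on $\HH^j$. By Lemma \ref{lift}, the other half of $\HH^j$ has a $\theta$-immersion into $\{t\leq s_0\}$ that fits with the box.

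We now have finitely many $\theta$-immersions of $\HH^j$, with trivial structures, that satisfy (c) after reparametrisation. Since $2j<2k$ and $2(j+1)<n$, general position makes their discs embedded and disjoint from each other and from the given cores. The same dimension count applies to level-preserving perturbations in the intervals. Move the centre of each disc into the ends if necessary, and straighten the embedding near the centre so that (b) holds. A generic vertical segment misses $W$ and all the cores. This gives the surgery data.

Perform the moves. The discs $A$ of the data of the first kind represent the chosen classes, by Lemma \ref{marking}. So the union of $W^\circ_{\leq s_0}$ with these discs is $(j+1)$-connected over $B$. Its inclusion in $W'_{\leq s_0}$ is $j$-connected by Lemma \ref{preserve}. Hence $W'_{\leq s_0}\to B$ is $(j+1)$-connected.

Similarly, the union of $W'_{s_i}$ with parallel copies of the chosen $j$-discs has a $j$-connected inclusion in $W'_{[s_i,s_{i+1}]}$. This remains true after adding the $(j+1)$-cells $A\cap\{t\geq s_i\}$. The enlarged union deformation retracts to $W'_{s_i}$, so $(W'_{[s_i,s_{i+1}]},W'_{s_i})$ is $j$-connected. The other admissibility conditions follow by composition.
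\end{proof}

\subsection{Parametrised surgery}

\begin{proposition}\label{contractible}
The space $|X^j_\bullet(Q)|$ is weakly contractible for $0\leq j\leq k$.
\end{proposition}
\begin{proof}
A map from a compact manifold to $|X^j_\bullet(Q)|$ is represented by a family $W(p)$ in $\Psi(Q)$ and a finite partition of unity $\lambda_s$ such that $\{s:\lambda_s(p)>0\}$ is $j$-admissible for $W(p)$. Every non-empty set of positive regular values is $0$-admissible, since $B$ is connected and $W$ meets the base disc. Sard's theorem and Lemma \ref{select} give $|X^0_\bullet(Q)|\simeq\Psi(Q)\simeq *$.

Assume the result for some $j<k$. A map $\partial D^m\to|X^{j+1}_\bullet(Q)|$ extends to a map $D^m\to|X^j_\bullet(Q)|$. Shrink the partition of unity so that the admissibility conditions hold on the closed supports. Choose disjoint closed intervals $J_s$ around the finitely many values $s$, such that $J_s$ is regular over the support of $\lambda_s$. Choose $T$ with all $J_s\subset(0,T-1)$. Let $\J(p)$ consist of the $J_s$ with $p\in\mathrm{supp}\,\lambda_s$.

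Say that a finite set of surgery data is \textit{complete} if it is as in Lemma \ref{complete}. For $p'$ near $p$, we have $\J(p')\subseteq\J(p)$. Moreover, near $\{t\leq T+1\}$, the submanifold $W(p')$ is the image of $W(p)$ under a small isotopy. This isotopy can be chosen to preserve $t$ near the intervals and to be the identity near the segments of given data. So every complete set at $p$ extends to a local family of complete sets.

Take such local families as the vertices of a complex, whose simplices at $p$ are given by disjointness of all cores. By Lemma \ref{complete}, finitely many vertices at $p$ always have a common neighbour. So the complex at $p$ is contractible, and Lemma \ref{select} gives a selection. From its barycentric coordinates we obtain finitely many local families and smooth functions $\chi_i:D^m\to[0,1]$ with the following properties. The $i$-th family is defined near $\mathrm{supp}\,\chi_i$, the cores are disjoint where the supports overlap, and at every point some $\chi_i$ equals $1$.

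By compactness, the moves can be given disjoint supports. Parametrise each of them by $[0,1]$, constantly near the ends. For $u\in[0,1]$, perform the moves of the $i$-th family up to time $u\chi_i(p)$, using Lemma \ref{marking}. This gives a family $W(p,u)$ of marked submanifolds of $N'=N\setminus([T,\infty)\times Q')$, where $Q'\subset\mathrm{int}\,Q$ is a slightly smaller union of closed discs. The identity of $N$ is isotopic to an embedding into $N'$, relative to $\{t\leq T-1\}$ and a neighbourhood of $\partial N$. Pulling back along this isotopy first, we may regard $W(p,u)$ as a homotopy in $\Psi(Q)$.

Let $r$ be the total number of surgery data, and choose $r+1$ values in each $J_s$, including $s$. At every $(p,u)$, each interval of $\J(p)$ contains a chosen value that is regular. If $p\in\partial D^m$, these regular values form a $(j+1)$-admissible set by Lemma \ref{preserve}. The same holds if $u=1$: first perform a complete set with $\chi_i(p)=1$, and then apply Lemma \ref{preserve} to the other data. A partition of unity therefore lifts $W(p,u)$ to $|X^{j+1}_\bullet(Q)|$ over $\partial D^m\times[0,1]\cup D^m\times\{1\}$, extending the given lift at $u=0$. This is the required null-homotopy. The case $m=0$ shows that the space is non-empty.
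\end{proof}

\subsection{The homology fiber sequences}

\begin{proposition}\label{acyclic}
Let $M$ be compact and full, and let $B$ be connected with finite $k$-skeleton. Then $\A_\infty(M,\delta)$ has the integral homology of a point.
\end{proposition}
\begin{proof}
By isotopy extension, $X^k_r(Q)\to Z_r(Q)$ is a fibration. Its fibers are the spaces $\A$ of the manifolds $\{t\leq s_0\}$. The face map $d_0$ acts on the fibers by gluing $W_{[s_0,s_1]}$, and the other face maps act as the identity. Pass to the homotopy colimit over the stabilisations at the base disc, and let $X(Q)\to Z(Q)$ be the resulting map of realisations. Base $Z(Q)$ at the empty submanifold with the marking that is constant along the ends. By Theorems \ref{cobordisms} and \ref{gct}, there is a homology fiber sequence
\[
\A_\infty(M,\delta)\longrightarrow X(Q)\longrightarrow Z(Q).
\]
The total space is weakly contractible by Proposition \ref{contractible}.

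Now take two disjoint discs $Q_1,Q_2$ and let $Q=Q_1\sqcup Q_2$. Extension by the empty submanifold gives maps $i_a:Z(Q_a)\to Z(Q)$, for $a=1,2$. They are covered by maps of the fiber sequences which are equivalences on the fibers. Restriction gives a map $r:Z(Q)\to Z(Q_1)$ with $ri_1=\mathrm{id}$. The composite $ri_2$ is null-homotopic, because it factors through the contractible space of weighted sets of levels on the empty submanifold.

The images of $X(Q_1)$ and $X(Q_2)$ in $Z(Q)$ lie in the same component. Applying $r$, we see that $X(Q_1)$ maps to the base component of $Z(Q_1)$. So $\A_\infty(M,\delta)$ is non-empty, and it has the homology of each of the three loop spaces. The maps $\Omega i_1$ and $\Omega i_2$ are homology equivalences, and therefore so is $\Omega r$. Thus $\Omega(ri_2)$ is a null-homotopic homology equivalence, and the result follows.
\end{proof}

We can now prove the main theorem. Here $\theta$ is an arbitrary structure.

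\begin{theorem}\label{main}
Let $k\geq2$ and $q\geq3$. Let $M$ be a compact connected manifold of dimension $2k+q$, and let $\delta$ be a boundary condition with non-empty submanifold. Let $f\in\Bun(M,\delta)$ be such that $B_f$ is connected and has the homotopy type of a complex with finite $k$-skeleton. Then the homotopy fiber over $f$ of the stable scanning map
\[
\ho_g\,\E^\theta(M_g,\delta_g)\longrightarrow\Bun(M,\delta)
\]
has the integral homology of a point. In particular, this map is acyclic over every path component that contains the image of a connected saturated submanifold.
\end{theorem}
\begin{proof}
Factor the map underlying $f$ as a weak homotopy equivalence $M\to Y'$ followed by a fibration $Y'\to Y$. The preimages $B'$ and $C'$ of $B$ and $C$ define a structure $\theta'$ whose union is equivalent to $Y'$, and $B'\simeq B_f$. Up to weak homotopy equivalence, a $\theta'$-structure on a pair is a $\theta$-structure together with a lift of its underlying map to $Y'$. So the scanning map for $\theta'$ is a homotopy pullback of the one for $\theta$, and their homotopy fibers agree.

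The lift to $Y'$ extends over all $M_g$, since $M\to M_g$ is a homotopy equivalence. For the same reason, a lift of a trivial structure on $\HH^k$ extends along $\iota$. Thus the given stabilisations lift to stabilisations for $\theta'$. The manifold $M$ is full for $\theta'$, and saturation becomes the condition that $W\to B'$ is $k$-connected. Hence the homotopy fiber in question is the space $\A_\infty(M,\delta)$ for $\theta'$, and Proposition \ref{acyclic} applies.

Finally, if $W$ is compact, connected and saturated, then $B_f$ is obtained from $W$ by attaching cells of dimension greater than $k$. So $B_f$ satisfies the hypothesis.
\end{proof}

\begin{remark} (closed manifolds) If $M$ is closed, the theorem applies to the complement of an open ball. It then describes the closed submanifolds of $M$ that meet this ball in a fixed standard disc.
\end{remark}

\section{The Stable Homology of Spaces of Submanifolds}\label{sec5}

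\subsection{Oriented submanifolds}

\begin{corollary}
The map \eqref{intro1} is acyclic. If $q\geq k+2$, then an oriented submanifold $W$ is saturated if and only if its Gauss map $W\to\Gr^+_{2k}(TM)$ is $k$-connected.
\end{corollary}
\begin{proof}
Take $B=BSO(2k)\times BO(q)$ and $C=BO(n)$, with $\xi$ pulled back from $BO(n)$. The space of $\theta$-structures on a pair $(N,V)$ is equivalent to the set of orientations of $V$. The homotopy fiber of $Y\to BO(n)$ is the Thom space $\Th$ of the normal bundle over $\Gr^+_{2k}(\R^n)$. So $\Bun(M,\delta)$ is equivalent to $\Gamma_\partial(\Th(TM)\to M)$, and \eqref{scan} becomes the Pontryagin--Thom map \eqref{intro1}.

The homotopy fiber of $B_f\to\Gr^+_{2k}(TM)$ is $\Omega\Th$, which is $(q-2)$-connected and of finite type. Hence every $f$ satisfies the hypothesis of Theorem \ref{main}. If $q\geq k+2$, then this map is $(k+1)$-connected, which gives the last statement.
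\end{proof}

\subsection{Arbitrary isotopy classes} Let $M$ be compact and connected, and let $W\subset M$ be connected with non-empty boundary. Let $W_g\subset M_g$ be its $g$-fold stabilisation, and let $\E(W_g)$ be the space of submanifolds isotopic to $W_g$ relative to the boundary. We associate a structure $\theta_W$ to $W$ in two steps.

First, let $E$ be the exterior of $W$. Factor its tangent classifier as
\[
E\to C\to BO(n),
\]
where the first map is $(k+1)$-connected and the homotopy fibers of the second have $\pi_i=0$ for $i>k$. Let $L$ be the classifying space for vector bundles $\gamma,\nu$ of ranks $2k,q$ together with a lift to $C$ of the classifying map of $\gamma\oplus\nu$ over $S(\nu)$. There is a tautological map $W\to L$. Second, factor this map as
\[
W\to B\to L,
\]
where the first map is $k$-connected and the homotopy fibers of the second have $\pi_i=0$ for $i\geq k$. This defines $\theta_W$ and a $\theta_W$-structure on $(M,W)$, with a boundary condition $\delta$.

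Let $G$ be the grouplike monoid of self-equivalences of $\theta_W$ relative to the structure on the boundary outside the base disc. An element is a self-equivalence of $C$ over $BO(n)$ together with one of $B$ over the induced self-equivalence of $L$. Mapping spaces and actions are understood in the homotopy coherent sense.

\begin{theorem}\label{every}
There is a map
\[
\ho_g\,\E(W_g)\longrightarrow\Bun(M,\delta)\hq G
\]
that is acyclic onto the path component which it hits.
\end{theorem}
\begin{proof}
Call a $\theta_W$-structure on a pair $(M_g,W')$ with exterior $E'$ \textit{minimal} if $E'\to C$ is $(k+1)$-connected and $W'\to B$ is $k$-connected. For a minimal structure, $M_g\to Y$ is an isomorphism on fundamental groups. With any local coefficients, there is an exact sequence
\[
H_i(C,E')\to H_i(Y,M_g)\to H_{i-q}(B,W').
\]
So $M_g\to Y$ is $(k+1)$-connected. Then so is $B_f\to B$, and hence the structure is saturated.

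We note two cases in which structures extend with a contractible space of choices. The first is the extension over the base disc from its boundary. Here the homotopy type of the exterior does not change, and the submanifold gains a cell of dimension $2k-1>k$. The second is the extension over $\Sigma$ from $\partial_-\Sigma$. Here the exterior gains cells of dimension at least $k+2$, by Lemma \ref{exterior}, and the submanifold gains cells of dimension $k$. So the space of extensions is empty or contractible, and it is non-empty because stabilisations exist.

It follows that $G$ acts on the source and the target of \eqref{scan} and that this map is equivariant. The same count of cells shows that stabilisation preserves minimality.

Let $\widetilde\E_g$ be the space of $W'\in\E(W_g)$ with a minimal structure that satisfies the boundary condition. It is a $G$-invariant union of path components of $\E^{\theta_W}(M_g,\delta_g)$. By the uniqueness of Moore--Postnikov factorisations, a minimal structure is the same as an equivalence $\theta_{W'}\simeq\theta_W$ relative to the boundary. Therefore $\widetilde\E_g\hq G\simeq\E(W_g)$. By Theorem \ref{main}, $\ho_g\widetilde\E_g$ maps acyclically onto a union of path components of $\Bun(M,\delta)$. Passing to homotopy orbits does not change the homotopy fibers.
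\end{proof}

\subsection{Unknotted submanifolds of a disc} Let $\E_g=\E(W_g)$ for the standard disc $W=D^{2k}\subset D^n$. Let $B$ be the $k$-connected cover of $\Gr_{2k}(\R^n)$, with its tautological bundle $\gamma$ and the orthogonal complement $\nu$. Let $S=S(\nu)\to C=P_kS$ be the $k$-th Postnikov stage, and let $Y=D(\nu)\cup_SC$.

\begin{theorem}
There is an acyclic map $\ho_g\,\E_g\to\Omega_0^nY$. If $q\geq k+2$, then $Y\simeq\Th(\nu)$.
\end{theorem}
\begin{proof}
Let $\theta$ be the structure given by $B$, $C$ and the trivial bundle $\xi$. A $\theta$-structure on $(D^n,W')$ includes a framing of $D^n$. We fix this framing on both sides of \eqref{scan}, by passing to homotopy fibers over the space of framings. This does not change the homotopy fibers of \eqref{scan}, and the target becomes $\Omega^nY$.

Since $S\to C$ is $(k+1)$-connected, so is $B\to Y$. Hence $B_f$ is $k$-connected, and every structure on a $(k-1)$-connected submanifold is saturated.

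A structure on $W'\in\E_g$ with the fixed framing consists of a lift of the Gauss map to $B$ and an extension of the resulting map to $C$ over the exterior. The pair $(W',\partial W')$ is $(k-1)$-connected, and the homotopy fiber of $B\to\Gr_{2k}(\R^n)$ has $\pi_i=0$ for $i\geq k$. The exterior is $k$-connected relative to its boundary, and $C$ has $\pi_i=0$ for $i>k$. So the space of structures relative to the boundary is empty or contractible. It is non-empty, by stabilising the standard disc. Thus $\E_g$ is equivalent to a path component of the space of saturated submanifolds, and Theorem \ref{main} applies.

If $q\geq k+2$, then $S$ is $k$-connected, so $C$ is contractible.
\end{proof}

\begin{corollary}\label{false}
Suppose that $q\leq k$ is even. Then
\[
\mathrm{colim}_g\,H_*(\E_g;\mathbb Q)\cong H_*(\Omega^n_0\Sigma^qB;\mathbb Q),
\]
and the scanning map $\ho_g\,\E_g\to\Omega_0^n\Th(\nu)$ is not a rational homology equivalence.
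\end{corollary}
\begin{proof}
The inclusion of a fiber $S^{q-1}\to S$ is $k$-connected, and $q-1<k$ is odd. So $S^{q-1}\to C$ is a rational equivalence, and therefore so is $S\to B\times C$. It follows that $Y$ is rationally the join $B*S^{q-1}\simeq\Sigma^qB$. This proves the first claim.

The scanning map to $\Omega^n_0\Th(\nu)$ factors through the collapse $Y\to Y/C=\Th(\nu)$. The inclusion of a factor in a join is null-homotopic, so this collapse is rationally the inclusion
\[
\Sigma^qB\longrightarrow\Sigma^qB\vee S^q.
\]
The Gauss map of $S^{2k}\subset\R^n$ lifts to $B$ and is detected by the Euler class of $\gamma$. Hence $\Sigma^qB$ is rationally a non-trivial wedge of spheres. The iterated Whitehead products of one of these spheres with $S^q$ give classes of arbitrarily high degree that are not in the image of the inclusion. So $\Omega_0^nY\to\Omega_0^n\Th(\nu)$ is not a rational homotopy equivalence. Since it is a map of connected loop spaces, it is not a rational homology equivalence either.
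\end{proof}

\end{document}
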